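\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cn}[1]{\|#1\|_{\mathrm{c}}}
\newcommand{\rn}[1]{\|#1\|_{\mathrm{r}}}
\newcommand{\on}[1]{\|#1\|_{\mathrm{oh}}}
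\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}

\title[A dichotomy via matricial growth]{A dichotomy for simple C*-algebras via matricial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a simple unital C*-algebra is either stably finite or purely infinite, provided that its polynomials of degree $L$ can be normed using matrices of size exponential in $L$. The theorem involves no nuclearity, no Cartan subalgebra, and no hypothesis on a type semigroup. If such an algebra has finitely many extreme traces and no amenable trace, then it has strict comparison. The main tool is a noncommutative Khintchine inequality in which a spectral gap compensates for the logarithm of the dimension. We deduce dichotomies for twisted crossed products with noncommutative coefficients and for non-Hausdorff groupoids, without assuming plain paradoxes, amenability, or aperiodicity.
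\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Tarski's theorem says that a group action either preserves a finitely additive probability measure or is paradoxical. Its proof has two steps. An argument of Hahn--Banach type shows that, in the absence of a measure, $n+1$ copies of the space fit inside $n$ copies for some $n$. A matching argument then removes the multiplicity $n$. For C*-algebras the second step can fail: R{\o}rdam \cite{Ror} constructed a simple nuclear C*-algebra that contains both an infinite projection and a nonzero finite one. It is therefore a basic problem to decide which simple C*-algebras are either stably finite or purely infinite.

For C*-algebras that come from dynamics, the usual answer builds the second step into the hypotheses \cite{RS, Rai, BL, RaS, KMP}. A very general result of this kind is due to Armstrong, Clark, an Huef, Mart\'inez, and Tolich \cite{ACHMT}. They treat simple crossed products by inverse semigroups, and assume that an associated dynamical Cuntz semigroup has \emph{plain paradoxes}, meaning that $(n+1)x \le nx$ implies $2x \le x$. As they point out, this is hard to check. For minimal amenable Hausdorff ample groupoids, the corresponding comparison property has recently been shown to be automatic \cite{GL, ET, LMW}. It can fail for nonamenable Cantor actions \cite{BP}, and R{\o}rdam's algebra itself has an amenable groupoid model \cite{KeM}. There are also abstract dichotomies, such as the one for finite nuclear dimension \cite{WZ}, but these start from strong regularity properties.

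In this paper we derive the dichotomy from a growth condition. Let $B$ be a unital C*-algebra, and suppose for the moment that it is finitely generated. We ask for a constant $K$ and unital completely positive (ucp) maps $\phi_L\colon B \to M_{N_L}$ such that
\begin{equation}\label{eq:intro}
N_L \le e^{KL} \quad\text{and}\quad \|y\| \le K\|\phi_L(y)\| \text{ for every $*$-polynomial $y$ of degree at most $L$.}
\end{equation}
This is a special case of what we call \emph{exponential matricial growth} (Definition~\ref{defn:growth}). The maps $\phi_L$ need not be approximately multiplicative, and there are no maps back into $B$. In examples they are compressions of regular representations to finite sets.

\begin{thmx}[Theorem~\ref{thm:dichotomy}]\label{A}
Let $B$ be a simple unital C*-algebra with exponential matricial growth. Then $B$ is either stably finite or purely infinite. It is purely infinite if and only if it has no tracial state.
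\end{thmx}

In particular, for crossed products with exponential matricial growth, the plain paradoxes hypothesis can be deleted from the dichotomy in \cite{ACHMT} (Corollary~\ref{cor:inverse}). The proof uses only the absence of \emph{amenable} traces, and so it also yields regularity on the stably finite side.

\begin{thmx}[Theorem~\ref{thm:strict}]\label{B}
Let $B$ be a simple unital C*-algebra with exponential matricial growth and no amenable tracial state. If $B$ has finitely many extreme tracial states, then it has strict comparison. If it has exactly one, then it is selfless and has stable rank one.
\end{thmx}

The growth condition can be verified using coarse geometry alone.

\begin{thmx}[Theorems~\ref{thm:crossed} and~\ref{thm:groupoid}]\label{Cthm}
The following C*-algebras have exponential matricial growth, and hence are stably finite or purely infinite whenever they are simple.
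\begin{enumerate}[label=\textup{(\alph*)}]
\item Reduced twisted crossed products for Lipschitz actions of finitely generated groups of finite Assouad--Nagata dimension on C*-algebras of finite metric dimension.
\item The reduced and essential C*-algebras of finitely generated ample groupoids, not necessarily Hausdorff, with finite Assouad--Nagata dimension and at most exponential complexity.
\end{enumerate}
\end{thmx}

Part~(a) covers, for example, all $C^1$ actions of hyperbolic groups on closed manifolds, with arbitrary stabilisers and arbitrary scalar twists. Neither part assumes that the action is amenable or aperiodic, or that it has dynamical comparison.

Our method goes back to Haagerup and Thorbj{\o}rnsen \cite{HT}, who used Gaussian sums $\sum_s x_s \otimes G_s$ to compare projections over exact C*-algebras; see also Pisier \cite{Pis2}. There the size of the random matrices $G_s$ depends on the elements $x_s$, and so it plays the role of Tarski's $n$. The new point here is that a \emph{bounded} number of scalar Gaussian sums is enough. We insert a random walk of length $L$ into the coefficients $x_s$. This costs a factor $\log N_L = O(L)$ in the usual noncommutative Khintchine inequality. It also makes $\|\sum_s x_s \otimes \overline{x_s}\|$ exponentially small, and Theorem~\ref{thm:gauss} shows that the two effects cancel. The multiplicity that remains depends only on $B$, and Glimm's lemma removes it. The dimensional factor is suppressed in a different way in \cite{BBvH}, by comparison with free semicircular elements. We do not need any asymptotic freeness.

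Strict comparison for nonnuclear algebras has been studied intensively since the work of Robert \cite{Rob1} and of Amrutam, Gao, Kunnawalkam Elayavalli, and Patchell \cite{AGKP}. Theorem~\ref{B} should be compared with Ozawa's results via boundary dynamics \cite{Oza}, with Bell's results on crossed products that have dynamical comparison \cite{Bell}, and with the recent approach via spectral gap and rapid decay in \cite{SG}. We split our Gaussian sums into two parts, much as Ozawa splits a semicircular element into an isometry and its adjoint.

Our results do not settle the dichotomy for arbitrary minimal actions of arbitrary groups, nor whether all C*-simple groups are selfless. Some hypothesis is certainly needed in Theorem~\ref{A}, even for nuclear algebras, because of \cite{Ror}.

Section~\ref{sec:prelim} contains background and two convexity lemmas. In Section~\ref{sec:growth} we define matricial growth, and in Section~\ref{sec:gauss} we prove the Khintchine inequality. We combine these in Section~\ref{sec:bounded} to obtain comparison with bounded multiplicity. Sections~\ref{sec:pi} and~\ref{sec:sf} treat the purely infinite and stably finite cases, and Section~\ref{sec:apps} contains the applications.

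\section{Preliminaries}\label{sec:prelim}

Throughout, $B$ is a unital C*-algebra and $T(B)$ is its set of tracial states, which may be empty.

\subsection{Cuntz comparison and traces}

For positive matrices $a,b$ over $B$, we write $a \preceq b$, or $[a] \le [b]$, if $a$ is a limit of elements $r^*br$. Addition is given by $[a]+[b] = [a \oplus b]$. We use the following facts from \cite[Section~2]{KR} without comment. If $a \le b$, then $a \preceq b$. We have $[a+b] \le [a]+[b]$, with equality if $ab=0$. If $\|a-b\| < \varepsilon$, then $(a-\varepsilon)_+ \preceq b$. Finally, $a \preceq b$ if $(a-\varepsilon)_+ \preceq b$ for all $\varepsilon>0$. The algebra $B$ is \emph{purely infinite} if $2[b] \le [b]$ for all $b \in B^+$.

We also use \emph{Glimm's lemma} (see \cite[Proposition~4.10]{KR}): in a simple unital infinite-dimensional C*-algebra, every nonzero hereditary subalgebra contains, for each $n$, a collection of $n$ nonzero positive elements that are pairwise orthogonal and Cuntz equivalent.

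We extend $\tau \in T(B)$ to $M_m(B)$ as $\tau \otimes \Tr$, and put $d_\tau(a) = \lim_n \tau(a^{1/n})$. We say that $B$ has \emph{strict comparison} if $a \preceq b$ whenever $b \neq 0$ and $d_\tau(a) < d_\tau(b)$ for all $\tau \in T(B)$.

Let $B \subseteq B(H)$. A tracial state of $B$ is \emph{amenable} if it extends to a state $\varphi$ of $B(H)$ such that $\varphi(bT) = \varphi(Tb)$ for all $b \in B$ and $T \in B(H)$. This does not depend on the faithful representation \cite[Section~6.2]{BO}. An algebra with no amenable tracial state is infinite-dimensional.

\subsection{Families of operators}

A \emph{family} is a finite tuple $c = (c_s)_s$ of operators $H_0 \to H$, or of elements of $B$. Its column, row, and operator Hilbert space norms are
\[
\cn{c} = \Big\|\sum_s c_s^*c_s\Big\|^{1/2}, \qquad
\rn{c} = \Big\|\sum_s c_sc_s^*\Big\|^{1/2}, \qquad
\on{c} = \Big\|\sum_s c_s \otimes \overline{c_s}\Big\|_{\min}^{1/2}.
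\]
For operators, $\on{c}^2$ is the norm of the map $Q \mapsto \sum_s c_sQc_s^*$ between spaces of Hilbert--Schmidt operators. The \emph{product} of two families is $cc' = (c_sc'_t)_{s,t}$. All three norms are submultiplicative for this product, and none of them increases under a representation of $B$.

The next lemma is a standard property of Pisier's space $OH$ \cite{Pis1}. We include the short proof.

\begin{lemma}\label{lem:split}
Let $c$ be a family of operators $\C^N \to H$. Then there are families $y$ and $z$ such that $c_s = y_s+z_s$ for all $s$, and $\rn{y}, \cn{z} \le \on{c}$.
\end{lemma}

\begin{proof}
We may assume that $c \neq 0$ and that $H$ is finite-dimensional. For density matrices $\rho$ on $H$ and $\sigma$ on $\C^N$, and with $z = c-y$, put
\[
F(y;\rho,\sigma) = \sum_s \big(\Tr(\rho\, y_sy_s^*) + \Tr(\sigma z_s^*z_s)\big).
\]
Fix $\rho$ and $\sigma$, and work in bases in which they are diagonal, with eigenvalues $\rho_i$ and $\sigma_j$. Minimising in each matrix entry separately, with $0/0=0$, gives
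\[
\inf_y F(y;\rho,\sigma) = \sum_{s,i,j} \frac{\rho_i\sigma_j}{\rho_i+\sigma_j}\,|c_s(i,j)|^2
\le \frac12 \sum_s \Tr\big(\rho^{1/2}c_s\sigma^{1/2}c_s^*\big) \le \frac12\on{c}^2.
\]
The function $F$ is continuous, convex in $y$, and affine on the compact convex set of pairs $(\rho,\sigma)$. By the minimax theorem,
$\inf_y \big(\rn{y}^2+\cn{z}^2\big) = \inf_y \max_{\rho,\sigma} F \le \frac12\on{c}^2 < \on{c}^2$.
\end{proof}

The following lemma is the analogue of Tarski's first step. It is a variant of results of Cuntz and Pedersen \cite{CP} and Haagerup \cite[Lemma~2.1]{Haa}.

\begin{lemma}\label{lem:spread}
Let $a \in B^+$ and $\gamma>0$, and suppose that $\tau(a)<\gamma$ for all $\tau \in T(B)$. Then there is a family $w$ in $B$ such that
\[
\rn{w}^2 \le \gamma \quad\text{and}\quad \tfrac34 a \le \sum_\beta w_\beta^*w_\beta \le a.
\]
\end{lemma}

\begin{proof}
The finite sums $\sum_i (y_i^*y_i - y_iy_i^*)$ form a real subspace $V$ of the self-adjoint part of $B$. If $\gamma-a+V$ were disjoint from the open convex cone of positive invertible elements, then the Hahn--Banach theorem would give a state $\tau$ that vanishes on $V$ and satisfies $\tau(a) \ge \gamma$. Such a state is tracial, so this is impossible. Hence there are $y_i \in B$ with
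\[
a + \sum_i y_iy_i^* \le h, \quad\text{where}\quad h = \gamma + \sum_i y_i^*y_i.
\]
Put $t_i = y_ih^{-1/2}$, $\Phi(x) = \sum_i t_i^*xt_i$, and $\Psi(x) = \sum_i t_ixt_i^*$. Then $\Phi(1) = 1-\gamma h^{-1}$ has norm less than $1$. Also $a+\Psi(h) \le h$, and so $\sum_{m<M}\Psi^m(a) \le h$ for all $M$, by induction. Let $w$ consist of all the products
\[
\gamma^{1/2}h^{-1/2}\,t_{i_m}\dotsm t_{i_1}\,a^{1/2}, \qquad 0 \le m < M.
\]
Then $\sum_\beta w_\beta w_\beta^* \le \gamma$, and
\[
\sum_\beta w_\beta^*w_\beta = a^{1/2}\sum_{m<M}\Phi^m\big(1-\Phi(1)\big)\,a^{1/2} = a^{1/2}\big(1-\Phi^M(1)\big)a^{1/2}.
\]
Now choose $M$ such that $\|\Phi(1)\|^M \le \frac14$.
\end{proof}

\section{Matricial growth}\label{sec:growth}

In this section we define the growth condition. It is in the spirit of Voiculescu's approximation entropy \cite{Voi}. We allow infinitely many generators and an exponentially small error, since both occur in applications.

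\begin{defn}\label{defn:growth}
A \emph{filtration} of $B$ is a sequence $(E_L)_{L \ge 1}$ of subsets of the closed unit ball such that $1 \in E_1$, $E_L^* = E_L$, $E_LE_M \subseteq E_{L+M}$, and $\bigcup_L E_L$ spans a dense subspace. We say that $B$ has \emph{exponential matricial growth} if there are a filtration, a constant $K \ge 1$, and ucp maps $\phi_L\colon B \to M_{N_L}$ with $N_L \le e^{KL}$ such that
\[
\|y\| \le K\|\phi_L(y)\| + e^{-L}
\]
for every $L$ and every $y$ in the absolutely convex hull of $E_L$.
\end{defn}

Suppose that $B$ has exponential matricial growth, and fix data as in the definition. For $y \in B$, let
\[
\nu(y) = \inf\Big\{\sum_{i=1}^\infty |\lambda_i|e^{L_i} : y = \sum_{i=1}^\infty \lambda_iy_i,\ \lambda_i \in \C,\ y_i \in E_{L_i}\Big\},
\]
and let $\BB = \{y \in B : \nu(y)<\infty\}$. The function $\nu$ is $*$-invariant, submultiplicative, and countably subadditive. Thus $\BB$ is a dense unital $*$-subalgebra of $B$, and $e^{y} \in \BB$ for all $y \in \BB$.

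\begin{lemma}\label{lem:norming}
For all $y \in \BB$ and $L \ge 1$, we have $\|y\| \le K\|\phi_L(y)\| + (K+1)e^{-L}\nu(y)$.
\end{lemma}

\begin{proof}
Take an expansion $y = \sum_i \lambda_iy_i$ with $\sum_i|\lambda_i|e^{L_i}<\infty$. Let $y'$ be the sum of the terms with $L_i \le L$, and let $s'$ and $s''$ be the sums of the $|\lambda_i|$ over $L_i \le L$ and over $L_i>L$, respectively. The sets $E_L$ increase with $L$, and $\|y-y'\| \le s''$. Hence
\[
\|y\| \le K\|\phi_L(y')\| + e^{-L}s' + s'' \le K\|\phi_L(y)\| + e^{-L}s' + (K+1)s''.
\]
The last two terms add up to at most $(K+1)e^{-L}\sum_i|\lambda_i|e^{L_i}$.
\end{proof}

The absence of amenable traces enters only through the following familiar spectral gap argument.

\begin{lemma}\label{lem:gap}
Suppose that $B$ has no amenable tracial state. Then there are unitaries $u_1,\dotsc,u_n \in \BB$ such that the family $u = (n^{-1/2}u_i)_i$ satisfies $\on{u}<1$.
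\end{lemma}

\begin{proof}
Represent $B$ faithfully on $H$, and let $\mathcal{U} = \{e^{ih} : h = h^* \in \BB\}$. Suppose that the conclusion fails, and fix $u_1 = 1, u_2,\dotsc,u_n \in \mathcal{U}$. Then there are Hilbert--Schmidt operators $Q$ with $\|Q\|_2=1$ for which $\|\frac1n\sum_i u_iQu_i^*\|_2$ is arbitrarily close to $1$. This forces each $\|u_iQu_i^*-Q\|_2$ to be arbitrarily small. A weak* limit point of the states $T \mapsto \Tr(Q^*TQ)$, as the finite set increases, is a state $\varphi$ satisfying $\varphi(vT) = \varphi(Tv)$ for all $v \in \mathcal{U}$. Since $\mathcal{U}$ spans a dense subspace of $B$, the restriction of $\varphi$ to $B$ is an amenable tracial state, which is a contradiction.
\end{proof}

\section{Gaussian sums}\label{sec:gauss}

Let $c = (c_s)_s$ be a family and let $k \ge 1$. Let $g_{js}$, for $1 \le j \le k$, be independent standard complex Gaussian variables, so that $\E|g_{js}|^2 = 1$. We write
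\begin{equation}\label{eq:D}
X_j(c) = \sum_s g_{js}c_s \quad\text{and}\quad D_k(c) = \sum_{j=1}^k X_j(c)^*X_j(c) - k\sum_s c_s^*c_s.
\end{equation}
The goal of this section is the following estimate. Its essential feature is the denominator.

\begin{thm}\label{thm:gauss}
Let $c$ be a family of operators $\C^N \to H$ with $\cn{c}, \rn{c} \le 1$. Suppose that $\on{c} \le \eta$, where $0<\eta<1/k$. Then
\[
\E\|D_k(c)\| \le \sqrt{k}\,\Big(16 + 128\,\frac{1+\log N}{\log(1/\eta)}\Big).
\]
\end{thm}

We first treat families for which one of the row and column norms is small.

\begin{lemma}\label{lem:fock}
Let $c = (c_s)_{s=1}^m$ be a family of operators $\C^N \to H$ with $\cn{c}, \rn{c} \le 1$. Suppose that $\sqrt{k}\,\cn{c}\rn{c} \le \varepsilon$, where $0<\varepsilon<1$. Then
\[
\E\|D_k(c)\| \le 4\,\frac{1+\log N}{\log(1/\varepsilon)}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal{K} = \C^k \otimes \C^m$, with standard basis $(e_{js})$, and let $\mathcal{F} = \bigoplus_{\ell \ge 0}\Sym^\ell\mathcal{K}$ be its algebraic symmetric Fock space. On $\mathcal{F} \otimes \mathcal{F}$, let $\sa_{js}$ and $\sbb_{js}$ be the annihilation operators of the first and second factors, and let $\Omega$ be the vacuum vector. The operators $\gamma_{js} = \sa_{js}^*+\sbb_{js}$ and their adjoints all commute. By Wick's formula, their $*$-moments in the vacuum state are those of the $g_{js}$. Hence, for every integer $p \ge 1$,
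\begin{equation}\label{eq:moment}
\E\Tr D_k(c)^{2p} = \sum_{i=1}^N \big\langle \Delta^{2p}(e_i \otimes \Omega),\, e_i \otimes \Omega\big\rangle,
\quad\text{where}\quad \Delta = \sum_{j,s,t}c_s^*c_t \otimes (\gamma_{js}^*\gamma_{jt}-\delta_{st}).
\end{equation}
The canonical commutation relations give $\Delta = \Delta_0+\Delta_++\Delta_+^*$, where
\[
\Delta_0 = \sum_{j,s,t}c_s^*c_t \otimes (\sa_{jt}^*\sa_{js}+\sbb_{js}^*\sbb_{jt})
\quad\text{and}\quad
\Delta_+ = \sum_{j,s,t}c_s^*c_t \otimes \sa_{jt}^*\sbb_{js}^*.
\]
Put $\HH_\ell = \C^N \otimes \Sym^\ell\mathcal{K} \otimes \Sym^\ell\mathcal{K}$. Then $\Delta_0$ preserves $\HH_\ell$, and $\Delta_+$ maps $\HH_\ell$ into $\HH_{\ell+1}$. We claim that
\begin{equation}\label{eq:blocks}
\|\Delta_0|_{\HH_\ell}\| \le 2\ell \quad\text{and}\quad \|\Delta_+|_{\HH_\ell}\| \le (\ell+1)\varepsilon.
\end{equation}

For the first inequality, let $(E_{st})$ be the matrix units of $M_m$, and consider the operators $P = \sum_{s,t}c_s^*c_t \otimes E_{ts}$ and $Q = \sum_{s,t}c_s^*c_t \otimes E_{st}$ on $\C^N \otimes \C^m$. We have $\|Q\| = \rn{c}^2 \le 1$. For $\xi = (\xi_s)_s$ and $\zeta = (\zeta_t)_t$, the Cauchy--Schwarz inequality gives
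\[
|\langle P\xi,\zeta\rangle| = \Big|\sum_{s,t}\langle c_t\xi_s, c_s\zeta_t\rangle\Big| \le \cn{c}^2\|\xi\|\|\zeta\|,
\]
and so $\|P\| \le 1$. On $\HH_\ell$, the operator $\Delta_0$ is the restriction of a sum of $\ell$ copies of $P$ and $\ell$ copies of $Q$, each acting on $\C^N$ and on the factor $\C^m$ of one copy of $\mathcal{K}$. This proves the first inequality.

For the second, recall that on $\Sym^\ell\mathcal{K}$ a creation operator acts by tensoring with a basis vector, projecting onto the symmetric tensors, and multiplying by $\sqrt{\ell+1}$. The vectors $e_{jt} \otimes e_{js}$ are orthonormal. So for $\zeta \in \HH_\ell$,
\[
\|\Delta_+\zeta\|^2 \le (\ell+1)^2\sum_{j,s,t}\|(c_s^*c_t \otimes 1)\zeta\|^2 \le (\ell+1)^2\,k\,\rn{c}^2\cn{c}^2\,\|\zeta\|^2.
\]
This proves \eqref{eq:blocks}.

Expand $\Delta^{2p}$ in \eqref{eq:moment} into $3^{2p}$ products. Each nonzero contribution corresponds to a path of length $2p$ through the levels $\ell = 0,1,2,\dotsc$ that starts and ends at $0$. If the highest level of the path is $h$, then at least $2h$ of its steps change level. By \eqref{eq:blocks}, its contribution has absolute value at most $(2h)^{2p}\varepsilon^{2h}$. Put $\lambda = \log(1/\varepsilon)$. The maximum of $h^{2p}\varepsilon^{2h}$ over $h \ge 0$ is $(p/(e\lambda))^{2p}$. Therefore
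\[
\E\|D_k(c)\| \le \big(\E\Tr D_k(c)^{2p}\big)^{1/(2p)} \le N^{1/(2p)}\,\frac{6p}{e\lambda}.
\]
Take $p = 1+\lfloor\log N\rfloor$. Then $N^{1/(2p)} \le \sqrt{e}$, and $6/\sqrt{e}<4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
Write $c = y+z$ as in Lemma~\ref{lem:split}. Then $\rn{y},\cn{z} \le \eta$, and hence $\cn{y},\rn{z} \le 2$. Since $k\eta<1$, Lemma~\ref{lem:fock} applies to $y/2$ and $z/2$ with $\varepsilon = \sqrt{\eta}$. It shows that $\E\|D_k(y)\|$ and $\E\|D_k(z)\|$ are both at most
\[
\Lambda = 32\,\frac{1+\log N}{\log(1/\eta)}.
\]
Let $Y$ and $Z$ be the columns with entries $X_j(y)$ and $X_j(z)$, formed using the same Gaussian variables, and put $\Sigma = \sum_s c_s^*c_s$. Then $D_k(c) = (Y+Z)^*(Y+Z)-k\Sigma$. We have $\|\sum_s y_s^*y_s-\Sigma\| \le \cn{z}(\cn{y}+\cn{c}) \le 3\eta$, and $k\cn{z}^2 \le 1$. Thus
\[
\E\|Y^*Y-k\Sigma\| \le \Lambda+3, \qquad \E\|Y\|^2 \le k+\Lambda+3, \qquad \E\|Z\|^2 \le \Lambda+1.
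\]
By the Cauchy--Schwarz inequality,
\[
\E\|D_k(c)\| \le 2\Lambda+4+2\sqrt{(k+\Lambda+3)(\Lambda+1)} \le 4\sqrt{k}\,(\Lambda+4). \qedhere
\]
\end{proof}

\section{Comparison with bounded multiplicity}\label{sec:bounded}

We now carry out the analogue of Tarski's second step, up to a multiplicity that depends only on $B$. Simplicity is not needed here.

\begin{thm}\label{thm:bounded}
Suppose that $B$ has exponential matricial growth and no amenable tracial state. Then there is an integer $k$ with the following property. For every full $b \in B^+$ there exists $\gamma>0$ such that, for all $a \in B^+$,
\[
d_\tau(a)<\gamma \text{ for all } \tau \in T(B) \quad\implies\quad [a] \le k[b].
\]
\end{thm}

The main step is the following proposition. Its constant does not depend on the families $f$ and $w$, or on their sizes.

\begin{prop}\label{prop:key}
Suppose that $B$ has exponential matricial growth and no amenable tracial state. Then there is a constant $\kappa$ with the following property. Let $f$ and $w$ be families in $B$ such that
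\[
\sum_\alpha f_\alpha^*f_\alpha = 1, \qquad \cn{w} \le 1, \qquad \rn{f}\rn{w} \le 1.
\]
Then for every $k \ge 1$ there are $X_1,\dotsc,X_k \in \sum_\alpha f_\alpha B$ such that
\[
\Big\|\frac1k\sum_{j=1}^k X_j^*X_j - \sum_\beta w_\beta^*w_\beta\Big\| \le \frac{\kappa}{\sqrt{k}}.
\]
\end{prop}

\begin{proof}
Take $u$ as in Lemma~\ref{lem:gap}, and choose $\rho \in (0,1)$ with $\on{u} \le \rho$. Note that $\cn{u} = \rn{u} = 1$. Put $\lambda = n^{-1/2}\sum_i\nu(u_i)$, choose an integer $t \ge 1$ with $e^t>\lambda^2$, and set
\[
\kappa_0 = K\Big(16+\frac{128Kt}{\log(1/\rho)}\Big).
\]
Call a pair of families $(f,w)$ \emph{admissible} if $\cn{f}\cn{w} \le 1$ and $\rn{f}\rn{w} \le 1$. We claim that, for every admissible pair and every $k$,
\begin{equation}\label{eq:claim}
\limsup_{L\to\infty}\ \E\|D_k(fu^Lw)\| \le \kappa_0\sqrt{k},
\end{equation}
where $fu^Lw$ is the product family.

Suppose first that the entries of $f$ and $w$ lie in $\BB$, and write $x = fu^Lw$. Submultiplicativity gives a constant $M \ge 1$, independent of $L$, such that
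\[
\cn{x},\rn{x} \le 1, \qquad \on{x} \le M\rho^L, \qquad \sum_s\nu(x_s) \le M\lambda^L.
\]
Let $\phi_{tL} = V^*\pi(\cdot)V$ be a Stinespring dilation, and put $c_s = \pi(x_s)V$. The three norms of $c$ are at most those of $x$, and $\phi_{tL}(D_k(x)) = D_k(c)$. For large $L$, Theorem~\ref{thm:gauss} applies with $\eta = M\rho^L$, and gives
\[
\E\|\phi_{tL}(D_k(x))\| \le \sqrt{k}\,\Big(16+128\,\frac{1+KtL}{L\log(1/\rho)-\log M}\Big).
\]
The right-hand side tends to $\kappa_0\sqrt{k}/K$. Moreover, since $\E|g_{js}g_{js'}| \le 1$,
\[
e^{-tL}\,\E\,\nu(D_k(x)) \le 2kM^2\lambda^{2L}e^{-tL} \longrightarrow 0.
\]
So \eqref{eq:claim} follows from Lemma~\ref{lem:norming} in this case.

Next let $G_L = X_1(u^L)$. Taking $f = w = (1)$ and $k=1$ in the case just proved shows that $\sup_L\E\|G_L\|^2<\infty$. For arbitrary families $f$ and $w$, we have
\[
X_j(fu^Lw) = \sum_{\alpha,\beta} f_\alpha\, G_L^{j,\alpha,\beta}\, w_\beta,
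\]
where the $G_L^{j,\alpha,\beta}$ are independent copies of $G_L$. Fix the index sets. Then $(f,w) \mapsto X_j(fu^Lw)$ is a bilinear map into the square-integrable $B$-valued random variables, and its norm is bounded independently of $L$. Since $D_k = \sum_j (X_j^*X_j - \E X_j^*X_j)$, it follows that the functions $(f,w) \mapsto \E\|D_k(fu^Lw)\|$ are equicontinuous in $(f,w)$ as $L$ varies. By approximating and then rescaling slightly, we can write every admissible pair as a limit of admissible pairs with entries in $\BB$. Hence \eqref{eq:claim} holds in general.

Finally, let $f$ and $w$ be as in the statement. This pair is admissible, and $x = fu^Lw$ satisfies $\sum_s x_s^*x_s = \sum_\beta w_\beta^*w_\beta$. By \eqref{eq:claim}, for some $L$ and some values of the Gaussian variables, we have $\|D_k(x)\| \le (\kappa_0+1)\sqrt{k}$. Take $\kappa = \kappa_0+1$ and $X_j = X_j(x)$.
\end{proof}

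\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Fix an integer $k>16\kappa^2$. Since $b$ is full and $B$ is unital, there are finitely many $v_\alpha \in B$ with $\sum_\alpha v_\alpha^*bv_\alpha = 1$. Put $f_\alpha = b^{1/2}v_\alpha$ and $\gamma = \rn{f}^{-2}$.

Suppose that $d_\tau(a)<\gamma$ for all $\tau \in T(B)$. Fix $\varepsilon>0$, and let $a' = \min\{a/(2\varepsilon),1\}$. Then $\tau(a') \le d_\tau(a)<\gamma$ for all $\tau$. Apply Lemma~\ref{lem:spread} to $a'$ to obtain a family $w$. Proposition~\ref{prop:key} then gives $X_1,\dotsc,X_k \in b^{1/2}B$ with $\|\frac1k\sum_jX_j^*X_j-a'\|<\frac12$. Therefore
\[
[(a-\varepsilon)_+] = [(a'-\tfrac12)_+] \le \sum_{j=1}^k[X_j^*X_j] \le k[b].
\]
Since $\varepsilon$ was arbitrary, $[a] \le k[b]$.
\end{proof}

When $B$ is simple, the multiplicity can be absorbed into $b$.

\begin{cor}\label{cor:weak}
Suppose that $B$ is simple, has exponential matricial growth, and has no amenable tracial state. For every nonzero $b \in M_m(B)^+$ there exists $\gamma>0$ such that $a \preceq b$ whenever $a \in M_m(B)^+$ satisfies $d_\tau(a)<\gamma$ for all $\tau \in T(B)$.
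\end{cor}

\begin{proof}
Take $k$ as in Theorem~\ref{thm:bounded}. Glimm's lemma, applied to a nonzero diagonal entry of $b$, gives a nonzero $e \in B^+$ with $mk[e] \le [b]$. Since $B$ is simple, $e$ is full. Let $\gamma$ be the number that Theorem~\ref{thm:bounded} assigns to $e$. Each diagonal entry of $a$ satisfies $d_\tau(a_{ii}) \le d_\tau(a)<\gamma$, and $a \le m\,(a_{11} \oplus \dotsb \oplus a_{mm})$. Hence $[a] \le \sum_i[a_{ii}] \le mk[e] \le [b]$.
\end{proof}

\section{Purely infinite C*-algebras and the dichotomy}\label{sec:pi}

\begin{thm}\label{thm:dichotomy}
Let $B$ be a simple unital C*-algebra with exponential matricial growth. Then $B$ is either stably finite or purely infinite. It is purely infinite if and only if it has no tracial state.
\end{thm}

\begin{proof}
If $B$ has a tracial state, then this state is faithful by simplicity. So $B$ is stably finite, and is not purely infinite. Suppose that $T(B)$ is empty. Then Corollary~\ref{cor:weak} applies, and its condition on $a$ is vacuous. Taking $m=2$, we obtain $2[b] \le 2[1] \le [b]$ for every nonzero $b \in B^+$.
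\end{proof}

We record the consequence for the dynamical Cuntz semigroup $\mathrm{Cu}(A)_\alpha$ of \cite{ACHMT}. A homomorphism into $[0,\infty]$ is called \emph{nontrivial} if it takes some value in $(0,\infty)$.

\begin{cor}\label{cor:inverse}
Suppose that a unital inverse semigroup $S$ acts via $\alpha$ on a unital exact C*-algebra $A$, and that $A \rtimes_\red S$ is simple and has exponential matricial growth. If there is a nontrivial order-preserving homomorphism $\mathrm{Cu}(A)_\alpha \to [0,\infty]$, then $A \rtimes_\red S$ is stably finite. Otherwise it is purely infinite.
\end{cor}

\begin{proof}
By \cite[Theorem~5.8]{ACHMT}, when $A$ is exact and the crossed product is simple, such a homomorphism exists if and only if the crossed product is stably finite. Now apply Theorem~\ref{thm:dichotomy}.
\end{proof}

\section{Stably finite C*-algebras}\label{sec:sf}

Corollary~\ref{cor:weak} compares very small elements with a given one. To obtain strict comparison, we use the tracial von Neumann algebra to deal with all but a very small part of $a$.

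\begin{thm}\label{thm:strict}
Let $B$ be a simple unital C*-algebra with exponential matricial growth and no amenable tracial state. If $B$ has finitely many extreme tracial states, then it has strict comparison. If it has exactly one, then it is selfless and has stable rank one.
\end{thm}

\begin{proof}
If $T(B)$ is empty, then strict comparison is Corollary~\ref{cor:weak}. So assume that it is nonempty, and fix $a,b \in M_m(B)^+$ with $d_\tau(a)<d_\tau(b)$ for all $\tau \in T(B)$. Since there are finitely many extreme traces, $\delta = \min_\tau(d_\tau(b)-d_\tau(a))$ is positive.

We first set aside a small part of $b$. By Glimm's lemma, the hereditary subalgebra generated by $b$ contains a positive element $c$ of norm $1$ with $d_\tau(c)<\delta$ for all $\tau$. Put
\[
e = \min\{2c,1\}, \qquad b_0 = (c-\tfrac12)_+, \qquad b_1 = (1-e)b(1-e).
\]
Then $b_0 \neq 0$, and $b_0$ and $b_1$ are orthogonal elements of this hereditary subalgebra. So $[b_0]+[b_1] \le [b]$. Since $b \le 2b_1+2ebe$ and $ebe \preceq c$, we have $d_\tau(b_1)>d_\tau(a)$ for all $\tau$. Let $\gamma$ be the number that Corollary~\ref{cor:weak} assigns to $b_0$, and fix $\varepsilon>0$.

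Let $\mathcal{M}$ be the weak closure of $M_m(B)$ in the direct sum of the GNS representations of the extreme traces. It is a finite direct sum of finite factors, one for each extreme trace. Hence there is a partial isometry $v \in \mathcal{M}$ from the support projection of $a$ into that of $b_1$. The elements $r_t = (b_1+t)^{-1/2}va^{1/2}$ satisfy $r_t^*b_1r_t \to a$ boundedly and strongly as $t \downarrow 0$. By Kaplansky's density theorem, there exists $r \in M_m(B)$ such that $\tau\big((a-r^*b_1r)^2\big)<\varepsilon^2\gamma$ for all $\tau \in T(B)$.

Put $z = (a-r^*b_1r-\varepsilon)_+$. Chebyshev's inequality gives $d_\tau(z)<\gamma$ for all $\tau$, and so $z \preceq b_0$. We have $a-\varepsilon \le r^*b_1r+z$. Multiplying this inequality on both sides by $(a-\varepsilon)_+$ shows that
\[
[(a-\varepsilon)_+] = [(a-\varepsilon)_+^3] \le [r^*b_1r+z] \le [b_1]+[b_0] \le [b].
\]
Thus $a \preceq b$.

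For the last statement, Robert \cite{Rob2} proved that a simple unital infinite-dimensional C*-algebra with a unique tracial state, and with strict comparison with respect to it, is selfless. Selfless tracial C*-algebras have stable rank one by \cite[Theorem~3.1]{Rob1}.
\end{proof}

\section{Applications to crossed products and groupoid C*-algebras}\label{sec:apps}

We now verify the growth condition for the algebras in Theorem~\ref{Cthm}.

\subsection{Assouad--Nagata dimension}

We use the large-scale version of this notion. A collection of pseudometric spaces has \emph{finite Assouad--Nagata dimension} if there are integers $m$ and $C$ with the following property. For every $r \ge 1$, each space $\Gamma$ in the collection can be partitioned into sets $\Gamma_0,\dotsc,\Gamma_m$, and each $\Gamma_i$ into pieces of diameter at most $Cr$ whose mutual distances exceed $r$.

The next lemma is the usual proof of operator norm localisation \cite{CTWY}, with the radius made explicit. For $U \subseteq \Gamma$, we write $P_U$ for the projection of $\ell^2(\Gamma,H)$ onto $\ell^2(U,H)$.

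\begin{lemma}\label{lem:ONL}
Let $\Gamma$, $m$, and $C$ be as above. Let $T \in B(\ell^2(\Gamma,H))$ be an operator whose matrix entries vanish on pairs of points at distance greater than $L$, where $L \ge 1$. Then
\[
\|T\| \le (m+1)\sup_F\|P_FTP_F\|,
\]
where $F$ ranges over the closed balls of radius $R = (2C+1)L$.
\end{lemma}

\begin{proof}
Take $r = 2L$. The pieces $U$ of $\Gamma_i$ have disjoint $L$-neighbourhoods, so the operators $TP_U$ have orthogonal ranges. Hence $\|TP_{\Gamma_i}\| = \sup_U\|TP_U\|$. If $F$ is a ball of radius $R$ centred in $U$, then $TP_U = P_FTP_FP_U$. Now sum over $i$.
\end{proof}

\subsection{Twisted crossed products}

Let $G$ be a discrete group. We call a length function $\ell\colon G \to [0,\infty)$ \emph{tame} if its balls are finite and grow at most exponentially, and the pseudometric $\ell(gh^{-1})$ has finite Assouad--Nagata dimension. The word length of a finitely generated group of finite Assouad--Nagata dimension is tame. This includes all hyperbolic groups, by \cite{BDS}. Further examples are the functions $\ell(g) = d(o,go)$ for proper isometric actions on finite products of bounded-degree trees and symmetric spaces of noncompact type; see \cite{LS}.

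The next definition is modelled on Kerr's matricial approach to quantum metric spaces \cite{Kerr}.

\begin{defn}
Let $A \subseteq B(H)$ be a unital C*-algebra. Let $\Lip\colon A \to [0,\infty]$ be a $*$-invariant seminorm that is finite on a dense set and satisfies $\Lip(1)=0$ and $\Lip(ab) \le \Lip(a)\|b\|+\|a\|\Lip(b)$. We say that $(A,\Lip)$ has \emph{finite metric dimension} if there is $d>0$ such that, for every $\delta \in (0,\frac12]$, there are $n \le \delta^{-d}$ and ucp maps $\psi\colon A \to M_n$ and $\psi'\colon M_n \to B(H)$ with
\[
\|\psi'(\psi(a))-a\| \le \delta\Lip(a) \quad\text{for all } a \in A.
\]
An action $\alpha\colon G \curvearrowright A$ is \emph{Lipschitz} with respect to $\ell$ if there is $\lambda>0$ such that $\Lip(\alpha_g(a)) \le e^{\lambda\ell(g)}\Lip(a)$ for all $g$ and $a$.
\end{defn}

For example, let $X$ be a compact metric space of finite upper box dimension. Then $C(X)$ with the usual Lipschitz seminorm has finite metric dimension: let $\psi$ evaluate functions on a $\delta$-net, and define $\psi'$ using a partition of unity. An action of a finitely generated group by bi-Lipschitz homeomorphisms of $X$ is Lipschitz with respect to the word length.

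\begin{thm}\label{thm:crossed}
Let $G$ be a group with a tame length function, let $\alpha$ be a Lipschitz action of $G$ on a C*-algebra $A$ of finite metric dimension, and let $\sigma$ be a normalised circle-valued $2$-cocycle on $G$. Then the reduced twisted crossed product $B = A \rtimes_{\alpha,\sigma,\red}G$ has exponential matricial growth. If $B$ is simple, then it is stably finite or purely infinite. If in addition $G$ is nonamenable and $B$ has finitely many extreme tracial states, then $B$ has strict comparison.
\end{thm}

\begin{proof}
Let $u_g \in B$ be the canonical unitaries, and put
\[
W_L = \{au_g : \|a\| \le 1,\ \Lip(a) \le e^{\lambda L}-1,\ \ell(g) \le L\}.
\]
Since $(e^{\lambda L}-1)+e^{\lambda L}(e^{\lambda M}-1) = e^{\lambda(L+M)}-1$, the Leibniz inequality gives $W_LW_M \subseteq W_{L+M}$. Thus the sets $E_L = W_L \cap W_L^*$ form a filtration.

Let $y = \sum_g a_gu_g$ lie in the absolutely convex hull of $E_L$. In the regular representation on $\ell^2(G,H)$, the matrix entry of $y$ at $(gx,x)$ is $\sigma(g,x)\,\alpha_{(gx)^{-1}}(a_g)$. Let $F$ be the ball of radius $R = (2C+1)L$ about the identity, and let $\chi\colon B \to M_{|F|}(A)$ be the compression to $F$. The other balls of this radius are the sets $Fz$. By the cocycle identity
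\[
\sigma(g,xz) = \sigma(gx,z)\,\sigma(g,x)\,\overline{\sigma(x,z)},
\]
the compression of $y$ to $Fz$ is obtained from $\chi(y)$ by applying $\alpha_{z^{-1}}$ entrywise and conjugating by a diagonal unitary. So Lemma~\ref{lem:ONL} gives $\|y\| \le (m+1)\|\chi(y)\|$.

Every entry of $\chi(y)$ has Lipschitz seminorm at most $e^{\lambda(R+L)}$. Choose $\psi$ and $\psi'$ for
\[
\delta = \frac{e^{-L-\lambda(R+L)}}{(m+1)|F|^2},
\]
and let $\phi_L$ be $\chi$ followed by the entrywise application of $\psi$. Since $\psi'$ is completely contractive, $\|\chi(y)\| \le \|\phi_L(y)\|+|F|^2\delta e^{\lambda(R+L)}$. Hence $\|y\| \le (m+1)\|\phi_L(y)\|+e^{-L}$. The matrices have size at most $|F|\delta^{-d}$, which is at most exponential in $L$.

If $G$ is nonamenable, then $B$ has no amenable tracial state, because a $B$-central state of $B(\ell^2(G,H))$ would restrict to an invariant mean on $\ell^\infty(G)$. The remaining assertions now follow from Theorems~\ref{thm:dichotomy} and~\ref{thm:strict}.
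\end{proof}

\subsection{Ample groupoids}

Let $\GG$ be an ample groupoid, not necessarily Hausdorff, with compact Hausdorff unit space $X$. Its reduced and essential C*-algebras are crossed products of $C(X)$ by an inverse semigroup; see \cite[Section~8]{ACHMT}. Here we call $\GG$ \emph{finitely generated} if there is a finite set $\Sigma$ of compact open bisections, closed under inversion and containing $X$, whose characteristic functions generate $C^*_\red(\GG)$.

For $x \in X$, let $\Gamma_x$ be the graph with vertex set $s^{-1}(x)$ that has an edge labelled $U$ from $\gamma$ to $U\gamma$ whenever $U \in \Sigma$ and $r(\gamma) \in s(U)$. We say that $\GG$ has \emph{finite Assouad--Nagata dimension} if the collection of these graphs does. Following Nekrashevych \cite{Nek}, the \emph{complexity} $p(R)$ is the number of isomorphism classes of rooted labelled balls of radius $R$ in these graphs.

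\begin{thm}\label{thm:groupoid}
Let $\GG$ be a finitely generated ample groupoid with compact Hausdorff unit space. Suppose that $\GG$ has finite Assouad--Nagata dimension, and that $p(R)$ grows at most exponentially. Then $C^*_\red(\GG)$ and $C^*_\ess(\GG)$ have exponential matricial growth. Each of them, if simple, is stably finite or purely infinite.
\end{thm}

\begin{proof}
Let $\pi_x$ be the regular representation on $\ell^2(\Gamma_x)$. Fix a nonempty set $Y \subseteq X$, and let $B_Y$ be the image of $C^*_\red(\GG)$ under $\bigoplus_{x \in Y}\pi_x$. Let $E_L$ consist of the images of the products of $L$ functions $1_U$ with $U \in \Sigma$. These sets form a filtration of $B_Y$.

Put $R = (2C+1)L$. The compression of such a product to a ball of radius $R$ is determined by the concentric labelled ball of radius $R+L$. From each isomorphism class of balls of radius $R+L$ occurring in the graphs $\Gamma_x$ with $x \in Y$, choose one representative. Let $\phi_L$ be the direct sum of the compressions to the concentric balls of radius $R$. This is a ucp map into matrices of size at most $p(R+L)|\Sigma|^R$. By Lemma~\ref{lem:ONL}, $\|y\| \le (m+1)\|\phi_L(y)\|$ for all $y$ in the span of $E_L$. Thus $B_Y$ has exponential matricial growth.

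Taking $Y = X$ gives $C^*_\red(\GG)$. For the essential algebra, put $\mathrm{E}(a)(x) = \langle\pi_x(a)\delta_x,\delta_x\rangle$. Recall that $C^*_\ess(\GG)$ is the quotient of $C^*_\red(\GG)$ by the ideal $J$ of those $a$ for which $\mathrm{E}(a^*a)$ vanishes off a meagre set (see \cite[Theorem~8.1]{ACHMT}). If $U$ is a product of elements of $\Sigma$, then $\mathrm{E}(1_U)$ is the characteristic function of the open set $U \cap X$. Let $Y$ be the complement in $X$ of the union of the boundaries of these countably many open sets. Then $Y$ is comeagre, and every function $\mathrm{E}(a)$ is continuous at every point of $Y$.

We claim that $J = \bigcap_{x \in Y}\ker\pi_x$. The right-hand side is contained in $J$ because $Y$ is comeagre. Conversely, let $a \in J$ and $x \in Y$. For every $c \in C^*_\red(\GG)$, the function $\mathrm{E}((ac)^*ac)$ vanishes on a dense set, and hence at $x$. So $\pi_x(a)\pi_x(c)\delta_x = 0$. Since $\delta_x$ is cyclic, $\pi_x(a) = 0$. Therefore $C^*_\ess(\GG) \cong B_Y$, and the last assertion follows from Theorem~\ref{thm:dichotomy}.
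\end{proof}

\end{document}
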